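\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Db}{\overline{\Delta}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Prym}{Prym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theorem style{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title[Polynomial Zilber--Pink bounds]{Uniform Zilber--Pink bounds for curves in abelian varieties, polynomial in the genus}
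\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a complex curve of genus $g$ in an abelian variety of dimension $n$, contained in no proper algebraic subgroup, has at most $g^{Cn}$ points on subgroups of codimension at least two. Here $C$ is absolute and effective. We assume a condition on the curves of genus at least two which it covers, which is vacuous if there are none. For an arbitrary curve over $\Qb$ we obtain a bound which is also polynomial in the height. We deduce that every curve of genus $g$ over a number field has at most $g^C8^\rho$ rational points, where $\rho$ is the Mordell--Weil rank of any one isotypic factor of its Jacobian of dimension at least two.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective complex curve of genus $g\geq2$, with Jacobian $J$. Let $f:X\to A$ be a morphism to an abelian variety of dimension $n$, inducing $\pi:J\to A$. We say that $X$ generates $A$ if $\pi$ is surjective. Write
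\[
A^{[2]}=\bigcup_{\operatorname{codim}H\geq2}H(\C),
\]
with $H$ running over algebraic subgroups. If $f(X)$ lies in no proper algebraic subgroup, then $f^{-1}(A^{[2]})$ is finite. This case of the Zilber--Pink conjecture is due to Habegger and Pila \cite{HP} over $\Qb$, and to Barroero and Dill \cite{BD} over $\C$. The recent preprint \cite{OAI} treats subvarieties of every dimension over $\Qb$, but gives no effective or uniform bound.

The next question is how large the set can be. Dogra and Pandit \cite{DP} bound its image modulo a prime $p>2g$ of good reduction, by a quantity doubly exponential in $n$. They bound the set itself under a property $(*)$ of $A$, which rules out elliptic factors, CM factors and factors of large multiplicity. The Zilber--Pink conjecture in families leads one to expect bounds in $g$ and $n$ alone (compare Stoll \cite{St}).

Such bounds are known for the Mordell--Lang problem in $J$, by Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Ku}. Yu, Yuan and Zhou \cite{YYZ} made them polynomial in $g$. For a proper quotient of $J$, however, the bound of Gao--Ge--K\"uhne \cite{GGK} depends on the degree of the image of $X$, and $A^{[2]}$ involves quotients in which this degree is unbounded. Even for the number of branches of $f(X)$ through one point, the recent bound of Dolce and Zucconi \cite{DZ} grows with the degree, as a power of its logarithm.

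We prove bounds which are free of the degree and polynomial in the genus. For a finite morphism of curves $q:X\to X'$, let $\Prym(q)$ be the identity component of the kernel of $q_*:J\to\Jac(X')$. We say that $f$ has \emph{property (P)} if, whenever $\pi(q^*\Jac(X'))$ has dimension at least two, it has no simple isogeny factor in common with $\pi(\Prym(q))$. For example, every $f$ has property (P) if $X$ has no map of degree $\geq2$ to a curve of genus $\geq2$. The factors of $A$ and their multiplicities are then unrestricted.

\begin{theorem}\label{thm:main}
There is an effectively computable absolute constant $C$ with the following properties. Let $\Gamma\subset A(\C)$ be a subgroup with $\dim_\Q\Gamma\otimes\Q=\rho<\infty$.
\begin{enumerate}
\item Let $f$ have property (P). Suppose that $X$ generates $A$, or that $\Gamma=0$ and $f(X)$ lies in no proper algebraic subgroup. Then
\[
\#f^{-1}(\Gamma+A^{[2]})\leq g^{Cn}\,8^{4n\rho}.
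\]
\item Let $f$ have property (P). If $X$ generates $A$ and $n\geq2$, then
\[
\#f^{-1}(\Gamma)\leq g^{C}\,8^{\rho}.
\]
\item If $X$ is defined over $\Qb$, then (1) and (2) hold without property (P), with $g$ replaced by $g(1+\omega_a^2)$. Here $\omega_a^2$ is the normalised self-intersection of Zhang's admissible dualising sheaf of $X$.
\end{enumerate}
\end{theorem}

In (1) and (2) there is no dependence on a prime, a height, a field of definition, a polarisation or an endomorphism ring. We do not know how to remove property (P) from them, and it is not implied by $(*)$. For isotypic factors it is not needed.

\begin{corollary}\label{cor:iso}
Let $X$ be any curve of genus $g\geq2$. Suppose that $X$ generates $A$, that $n\geq2$, and that $A$ has no simple factor in common with $\ker\pi$. Then $\#f^{-1}(\Gamma)\leq g^C8^\rho$. In particular, if $X$ and $\pi$ are defined over a number field $K$, then
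\[
\#X(K)\leq g^C\,8^{\rk A(K)}.
\]
\end{corollary}

For instance, at most $N^{O(1)}$ points of $X_0(N)$ become torsion in a given newform quotient of level $N$ and dimension at least two, whatever its modular degree. (Here we assume that the quotient shares no geometric factor with its complement.)

\subsection{The contracted diagonal and unlikely intersections}
The subgroups of $A$ give projectors $e\in\End(J)\otimes\R$, and these lie in a compact set. As in the work of R\'emond and Viada \cite{RV}, \cite{Vi}, this reduces the problem to a Bogomolov theorem and a Vojta inequality for the height $|e(\cdot)|^2$, uniform in $e$. We count small points by the Hodge index theorem and Elkies's inequality, following Looper--Silverman--Wilms \cite{LSW} and \cite{YYZ}. The count is governed by the ratio of $1+\omega_a^2$ to the height $Q$ of $X$ with respect to $e$. The main new result, Proposition \ref{prop:Q}, bounds this ratio by a power of $g$.

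Ullmo \cite{Ul}, Zhang \cite{Z3} and David--Philippon \cite{DaP} prove that $Q>0$ using the fact that $(x,y)\mapsto x-y$ contracts the diagonal. We use the same fact differently. We construct a section on $X\times X$ which vanishes to relative order $\varepsilon$ along the diagonal, at a cost in height of order $\varepsilon^3$. The rest of its divisor must then meet the diagonal arithmetically, to order $\varepsilon\,\omega_a^2$. If $Q$ were small, the Hodge index theorem on each component would limit this intersection to order $\varepsilon^{3/2}$. This requires that no other curve be nearly contracted, and that is where property (P) enters.

\subsection{Plan of the paper}
Section \ref{sec:heights} introduces the line bundles attached to $e$. Section \ref{sec:local} contains estimates for Green functions. In section \ref{sec:degree} we show that only the diagonal is nearly contracted, and in section \ref{sec:Q} we bound $Q$ from below. Section \ref{sec:vojta} proves the Vojta inequality. Section \ref{sec:count} completes the proofs of Theorem \ref{thm:main} and Corollary \ref{cor:iso}.

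\subsection{Notation}
The constants in $\ll$ and $O(\cdot)$ are absolute and effective. We write $a\preceq b$ for $a\leq g^{O(1)}b$.

Until \S\ref{sec:end}, $X$ is defined over a number field $K$. We enlarge $K$ freely, and assume that $X$ has split semistable reduction. Sums $\sum_v$ over places carry the weights $[K_v:\Q_v]/[K:\Q]$. We put $\one_v=1$ if $v\mid\infty$ and $\one_v=0$ otherwise, so $\sum_v\one_v=1$.

A \emph{class} is an integrable adelic $\Q$-line bundle \cite{Z2}. A real number $c$ also denotes a trivial bundle with constant metrics and height $c$. Products of classes are normalised arithmetic intersection numbers, $\deg$ denotes geometric ones, and $M(x)$ is the height of $x$ for the class $M$. Subscripts $1,2$ denote pullback by the projections $p_1,p_2:X\times X\to X$. For a holomorphic form, $|\omega|^2$ is the measure $\frac i2\omega\wedge\overline\omega$. Finally,
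\[
h:=1+\omega_a^2.
\]

\section{Heights attached to a quotient of the Jacobian}\label{sec:heights}
\subsection{Arithmetic intersection theory}
Nef classes have positive curvature measures, and non-negative intersection numbers on all subvarieties. If $s$ is a rational section of a class $M$ on a surface, then \cite{CT}
\begin{equation}\label{eq:ind}
M\cdot M'\cdot M''=M'\cdot M''\cdot\operatorname{div}(s)-\sum_v\int\log\|s\|_v\,c_1(M')c_1(M''),
\end{equation}
and similarly on a curve. We use three further results.

\begin{itemize}
\item \emph{The Hodge index theorem} (Faltings, Hriljac; \cite{YZ}). On a curve, if $\deg M=0$, then $-M^2$ is at least the N\'eron--Tate height of $M$, with equality if $M$ has curvature zero. On a surface, if $Y$ is nef and geometrically big and $\deg(MY)=0$, then $M^2\cdot Y\leq0$.
\item \emph{The Hilbert--Samuel formula} \cite[Theorem 5.2.2]{YZ2}. If $M$ is nef on a surface, then $kM$ has $\exp([K:\Q]M^3k^3/6+o(k^3))$ sections of sup norm at most $1$ at all places.
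\item \emph{Yuan's inequality} \cite[Theorem 2.2]{Y}. For ample hermitian $M,M'$ on an arithmetic threefold, the normalised sup norm Euler characteristic of $k(M-M')$ is at least $(M^3-3M^2M')k^3/6+o(k^3)$.
\end{itemize}

\subsection{The classes attached to a projector}
Let $\langle\,,\rangle$ and $|\cdot|$ be the N\'eron--Tate pairing and norm on $J(\Qb)\otimes\R$, normalised as in the Hodge index theorem. Fix a Rosati-symmetric idempotent $e\in\End(J)\otimes\Q$ whose image has dimension $r\geq2$. We call $e$ a \emph{projector}.

Given a $\Q$-divisor class $\xi$ of degree one, write $\bx=x-\xi$. Pulling back canonically metrised bundles from $J$ and $J\times J$ gives classes $L,N$ on $X$, and $P,P_e,Y$ on $X\times X$, with heights
\begin{gather*}
L(x)=|\bx|^2,\qquad N(x)=\frac{|e\bx|^2}{2r},\qquad Y(x,y)=\frac{|e(x-y)|^2}{2r},\\
P(x,y)=\langle\bx,\by\rangle,\qquad P_e(x,y)=\langle e\bx,e\by\rangle.
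\end{gather*}
A combination of these is nef whenever its quadratic form is positive semidefinite. We have $\deg L=2g$, $\deg N=1$ and $\deg(P_e^2)=-2r$. Also
\[
Y=N_1+N_2-P_e/r,\qquad\deg(Y^2)=2-2/r\geq1,
\]
and $Y$ is isometrically trivial on the diagonal $\Delta$.

Replacing $\xi$ by $\xi+t$ changes the divisor class of $N$ by $et/r$. As $1-e/r$ is invertible, there is a unique $\xi$ for which $N$ has divisor class $\xi$. We fix this $\xi$, and put
\[
Q=N^2,\qquad\mu=\mu_v=c_1(N)_v.
\]
At an infinite place, $\mu=\frac1r\sum_j|\omega_j|^2$, where $\omega_1,\dots,\omega_r$ is an orthonormal basis of the forms fixed by $e$. Since $2N_1+2N_2-Y$ is nef,
\begin{equation}\label{eq:triple}
\text{every triple product of $N_1,N_2,Y$ is $O(Q)$.}
\end{equation}

Let $G_v(x,y)$ be the Green function of $\mu$. Thus $dd^cG_v(x,\cdot)=\mu-\delta_x$ and $\int G_v(x,\cdot)\,d\mu=0$. These functions metrise $\mathcal O(x)$ and $\mathcal O(\Delta)$, giving classes $\overline x$ and $\Db$. The class $\overline x-N$ has curvature zero, so $(\overline x-N)(\overline y-N)=-\langle\bx,\by\rangle$. Hence, up to constants of height zero,
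\begin{equation}\label{eq:diag}
\Db=N_1+N_2-P-Q.
\end{equation}
So $\Ob:=-\Db|_\Delta=L-2N+Q$ is a metrised canonical bundle. Put
\[
\kappa=N\cdot\Ob=N\cdot L-Q.
\]

\begin{lemma}\label{lem:kappa}
We have $\omega_a^2\preceq\kappa$ and $Q\leq\kappa\leq N\cdot L\leq L^2\preceq\omega_a^2$.
\end{lemma}
\begin{proof}
Let $\xi_0$ be the canonical class divided by $2g-2$. In terms of Zhang's admissible metrics \cite{Z1}, $L=\omega_a+2\xi_a-\xi_a^2$. Squaring gives
\[
L^2=\frac g{g-1}\,\omega_a^2+(4g-4)|\xi-\xi_0|^2.
\]
From $(L-2gN)^2\leq0$ we get $\kappa\geq L^2/4g+(g-1)Q$. Also $L-N$ is nef. It remains to bound $|\xi-\xi_0|$.

Define $L_0,N_0$ using $\xi_0$ in place of $\xi$. The divisor class of $N_0-L_0/2g$ is $(1-e/r)(\xi-\xi_0)$. Hence
\[
\tfrac14|\xi-\xi_0|^2\leq-(N_0-L_0/2g)^2\leq N_0\cdot L_0\leq L_0^2\leq2\omega_a^2.\qedhere
\]
\end{proof}

\section{Local estimates}\label{sec:local}
In this section we describe all places in the same terms. To $v$ we attach a metric space $(M_v,d)$, a number $\ell_v$, and for each point $x$ a disc $D_x$ about $x$, with coordinate $|z|<1$. The use of hyperbolic geometry to obtain estimates polynomial in $g$ comes from \cite{YYZ}. We prove the rough versions that we need.

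\subsection{Discs and Green functions}
For finite $v$, let $M_v$ be the reduction graph and $\ell_v$ its total length. Let $D_x$ be the component of $X_v^{\mathrm{an}}-M_v$ containing $x$. We regard functions on $M_v$ as functions on $X^{\mathrm{an}}_v$ via the retraction. The disc $D_x$ maps into a coset of the kernel of reduction $J^+\subset J_v^{\mathrm{an}}$. On such a coset, canonically metrised bundles have generators of constant norm. In particular $\mu$ is supported on $M_v$. All of this is compatible with extension of the valued field.

For infinite $v$, let $\iota(x)$ be the minimum of $1$ and the hyperbolic injectivity radius at $x$. Let $M_v=X_v(\C)$ with the metric $ds_{\mathrm{hyp}}/\iota$, and let $\ell_v\geq1$ be its area. Let $D_x$ be the hyperbolic ball of radius $\iota(x)/2$. On $D_x$ the metric is comparable to $|dz|$. By the mean value inequality, $\mu$ has density $O(1)$ with respect to area.

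In both cases $M_v$ is connected, so a ball of radius $t\gg\one_v$ which is not all of $M_v$ has length or area $\gg t$. Thus $M_v$ has diameter $O(\ell_v)$, and for $\one_v\leq t\leq\ell_v$ with $t>0$,
\begin{equation}\label{eq:cells}
M_v\text{ has a partition into $O(\ell_v/t)$ cells of diameter at most $t$.}
\end{equation}
Moreover, for $a,b\geq0$ the bundle $k(aN_1+bN_2-P_e/r)$ has a generator $s$ on $D_x\times D_y$ with
\begin{equation}\label{eq:gen}
\log\|s\|_v=O\big(\one_v\,k(1+a+b)(|z|^2+|z'|^2)\big).
\end{equation}
At infinite places this holds because a hermitian form in the integrals $\int_0^z\omega_j$ and $\int_0^{z'}\omega_j$ is a potential.

\begin{lemma}\label{lem:green}
We can write $G_v=\lambda_v+F_v$, with $F_v$ a symmetric function on $M_v\times M_v$, so that the following hold.
\begin{enumerate}
\item For finite $v$, $\lambda_v(x,y)$ is $-\log|z(y)|$ if $y\in D_x$, and is zero otherwise. For infinite $v$, $\lambda_v=\log^+(1/d)+O(1)$.
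\item $F_v$ is $O(1)$-Lipschitz, and
\[
|F_v|\ll\ell_v,\qquad F_v(x,x)\geq-O(\one_v),\qquad\int F_v(x,\cdot)\,d\mu=O(\one_v).
\]
\item For distinct $x_1,\dots,x_m$ we have $\sum_{i\neq j}G_v(x_i,x_j)\geq-O(m\ell_v+\one_vm\log m)$.
\end{enumerate}
In particular, the coordinate on $D_x$ satisfies $\log\|dz\|_v(x)=O(\ell_v)$ in $\Ob$.
\end{lemma}
\begin{proof}
For finite $v$, let $F_v$ be the Green function of $\mu$ on the graph \cite{Z1}. It is a positive semidefinite kernel, with mean zero and slopes at most $1$. Everything follows.

Let $v$ be infinite, and take $y'\in D_y$ with coordinate $|z'|\leq1/8$. Let $\chi$ be a fixed cut-off function, equal to $1$ for $|z|\leq1/4$ and supported in $|z|\leq1/2$. Put
\[
w=G_v(\cdot,y)-G_v(\cdot,y')-\chi\log|1-z'/z|.
\]
Then $dd^cw$ is $O(1)$, is supported in $|z|\leq1/2$, and has integral zero. Integration by parts and Poincar\'e's inequality on $D_y$ show that $w$ has energy $O(1)$. Interior estimates then bound its oscillation on $|z|\leq3/4$, and the maximum principle bounds it everywhere. As $\int w\,d\mu=O(1)$, we get $w=O(1)$.

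Chaining this estimate, $G_v-\log^+(1/d)$ changes by $O(1+d(y,y'))$ when one argument moves from $y$ to $y'$. It therefore differs by $O(1)$ from a symmetric $O(1)$-Lipschitz function $F_v$. This has mean $O(1)$, so it is $O(\ell_v)$. If $\nu$ is normalised area on $D_x$, then $0\leq\iint G_v\,d\nu\,d\nu=F_v(x,x)+O(1)$.

For (3) we use Elkies's smoothing argument. Let $\nu_i$ be the uniform probability measure on the circle $|z|=1/(2\sqrt m)$ in $D_{x_i}$. Since $dd^cG_v\leq\mu$ in each variable,
\[
G_v(x_i,x_j)\geq\iint G_v\,d\nu_i\,d\nu_j-O(1/m).
\]
The sum of these integrals over all $i,j$ is non-negative. Each diagonal term is $O(\ell_v+\log m)$.
\end{proof}

\subsection{Summing over places}
\begin{lemma}\label{lem:ell}
We have $\sum_v\ell_v\preceq h$.
\end{lemma}
\begin{proof}
Let $\varphi_v\geq0$ be Zhang's invariant \cite{Z4}. De Jong \cite{dJ} proved that $\omega_a^2\geq\frac2{3g-1}\sum_v\varphi_v$. Cinkir \cite{Ci} proved that $\varphi_v\gg\ell_v$ for finite $v$. It remains to show that $\ell_v\preceq1+\varphi_v$ for infinite $v$.

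Let $\alpha_1,\dots,\alpha_g$ be an orthonormal basis of holomorphic forms. Up to an absolute factor, $\varphi_v$ is the sum of the energies of the entries of the trace-free part of the matrix of measures $(\frac i2\alpha_j\wedge\overline\alpha_k)$ \cite[\S2.5]{Z4}. So for holomorphic forms $\alpha,\beta$ of norm one, and any real function $\psi$,
\begin{equation}\label{eq:phi}
\Big(\int\psi\,(|\alpha|^2-|\beta|^2)\Big)^2\ll\varphi_v\int|d\psi|^2.
\end{equation}
Let $\gamma$ be a shortest closed geodesic, with collar conformal to $[-T,T]\times S^1$. By the collar lemma, $\ell_v\ll g(1+T)$. We may thus assume that $T/g$ is large.

Suppose that $\gamma$ separates. Take a harmonic form $\eta$ of norm one which is exact on the union of the collar and the right-hand side. Some unit length subcylinder of $[-T,-T/2]\times S^1$ carries $O(1/T)$ of its energy. Cut off a primitive of $\eta$ to a constant across this subcylinder. Since $\eta$ minimises energy in its class, its energy further to the right is $O(1/T)$. Let $\alpha$ be $\eta+i{*\eta}$, normalised, and construct $\beta$ with the sides exchanged. Let $\psi$ fall linearly from $1$ to $0$ across the middle half of the collar. Then \eqref{eq:phi} gives $\varphi_v\gg T$.

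Suppose that $\gamma$ does not separate. Take a maximal $c$-separated subset of $M_v$, for a small absolute $c$, and join points at distance at most $3c$. The cycles of this graph generate $H_1(M_v)$. So some simple cycle has non-zero intersection number with $\gamma$. Put a bump $2$-form of mass one at each vertex. For each edge choose a bounded $1$-form, supported in a chart, whose differential is the difference of the two bumps. Summing along the cycle gives a bounded closed form with a non-zero integral period on $\gamma$.

Its harmonic part yields $\alpha$ of norm one with $|\oint_\gamma\alpha|^2\gg1/\ell_v$. Hence $|\alpha|^2$ has mass $\gg T/\ell_v\gg1/g$ on $[-T/4,T/4]\times S^1$. Choose $\beta$ with $\oint_\gamma\beta=0$. By Fourier expansion, $|\beta|^2$ has mass $O(e^{-T})$ on the middle half of the collar. A tent function $\psi$ supported there gives $\varphi_v\gg T/g^2$.
\end{proof}

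\begin{lemma}\label{lem:bh}
For $x\in X(\Qb)$ we have $|\bx|^2\preceq N(x)+h$.
\end{lemma}
\begin{proof}
Since $G_v\geq-O(\ell_v)$, we have $L(x)\leq L\cdot\overline x+g^{O(1)}h$. Put $M=L-2gN$. By Lemma \ref{lem:kappa}, both $-M^2$ and $M\cdot N$ are $\preceq h$. The Hodge index theorem gives
\[
L\cdot\overline x=2gN(x)+M\cdot(\overline x-N)+M\cdot N\preceq N(x)+\sqrt h\,|\bx|+h.
\]
As $L(x)=|\bx|^2$, the lemma follows.
\end{proof}

\section{Degree estimates}\label{sec:degree}
\begin{definition}
A surjective $w\in\Hom(J,B)\otimes\Q$, with $\dim B\geq2$, is \emph{primitive} if $w\circ q^*$ is not surjective for any finite morphism $q:X\to X'$ of degree at least two. The projector $e$ is primitive if $J\to eJ$ is.
\end{definition}
Equivalently, for each such $q$, some non-zero form fixed by $e$ has trace zero along $q$. For a curve $Z\subset X\times X$, put $d_Z=\deg(N_1+N_2)|_Z$.

\begin{proposition}\label{prop:deg}
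If $e$ is primitive, then $\deg Y|_Z\succeq d_Z$ for every irreducible curve $Z\neq\Delta$ in $X\times X$ over $\Qb$.
\end{proposition}
\begin{proof}
This is clear for fibres, so suppose that $Z$ is not one. Embed $\Qb$ in $\C$. Then
\[
\deg Y|_Z=\frac1r\sum_j\int_Z|p_1^*\omega_j-p_2^*\omega_j|^2.
\]
Put $k=2^{13}g^5$. We may assume that $\deg Y|_Z\leq d_Z/2k$. Consider the correspondence
\[
\mathcal R=\tfrac12\Delta+\tfrac1{2d_Z}(Z+Z^t).
\]
It defines a lazy symmetric random walk on $X(\C)-X(\Qb)$. The probability $p$ of return after $k$ steps is the coefficient of $\Delta$ in $\mathcal R^k$.

On holomorphic forms, $\mathcal R$ acts by a self-adjoint operator $0\leq S\leq1$, with
\[
\langle(1-S)\omega,\omega\rangle=\frac1{2d_Z}\int_Z|p_1^*\omega-p_2^*\omega|^2.
\]
As $S^k\geq1-k(1-S)$, we get $\tr S^k\geq\sum_j\langle S^k\omega_j,\omega_j\rangle\geq3r/4\geq3/2$. The Lefschetz formula gives
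\[
p(2-2g)\leq\deg(\mathcal R^k\cdot\Delta)=2-2\tr S^k\leq-1.
\]
So $p\geq1/2g$. Conditioning on the last move of the walk gives $p\leq2^{-k}+2/d_Z$. Hence $d_Z\leq8g$.

Let $u$ be the distribution after $k$ steps from $x$. By the spectral theorem its Dirichlet energy is at most $\max_{0\leq t\leq1}t^{2k}(1-t)\leq1/2k$. Each edge has weight at least $1/2d_Z$. So $u$ changes by at most $\sqrt{8g/k}=1/(32g^2)$ along an edge. On a connected set of $8g$ vertices containing $x$ we would have $u\geq1/4g$, which is impossible. Thus the connected components of the graph have fewer than $8g$ vertices.

The components are permuted transitively by $\operatorname{Aut}(\C/\Qb)$, so they have a common size $m$, and $m\geq2$. Sending $x$ to its component defines a map $X\to\operatorname{Sym}^mX$. We obtain a morphism $q:X\to X'$ of degree $m$ whose general fibres are the components.

Choose $\omega$ of norm one, fixed by $e$, with trace zero along $q$. Its values $a_y$ on a general fibre, taken in a local coordinate on $X'$, sum to zero. As the fibre is connected,
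\[
\sum_y|a_y|^2\leq m^2\sum_{(y,y')\in Z}|a_y-a_{y'}|^2.
\]
Integrating over $X'$ gives $\deg Y|_Z\geq1/(rm^2)\succeq d_Z$.
\end{proof}

\section{Bounding the height of the curve from below}\label{sec:Q}
This section is devoted to the following result.
\begin{proposition}\label{prop:Q}
For every projector we have $Q\succeq1$. If $e$ is primitive, then $Q\succeq h$.
\end{proposition}

\subsection{The archimedean bound}
This part is a quantitative form of the comparison of measures of Ullmo and Zhang. At each infinite place, let $\Pi(x)$ be the orthogonal projection of $\C^r$ onto the line $[\omega_1(x):\dots:\omega_r(x)]$. Put $\psi(x,y)=\tr\Pi(x)\Pi(y)$. Then
\[
c_1(Y)^2=2(1-\psi)\,\mu\otimes\mu,\qquad\iint\psi\,d\mu\,d\mu=\frac1r,\qquad\iint\psi^2\,d\mu\,d\mu\geq\frac2{r(r+1)}.
\]
The last integral is the squared Hilbert--Schmidt norm of $\int\Pi^{\otimes2}d\mu$, an operator of trace one on $\operatorname{Sym}^2\C^r$, which gives the inequality. So $\psi$ has variance at least $1/3r^2$.

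Let $\Psi$ be the trivial bundle metrised by $e^{-\psi}$, and let $M=N_1-Y/\deg(Y^2)$. Then $\deg(MY)=0$, and $-M^2Y\ll Q$ by \eqref{eq:triple}. The number $M\Psi Y$ is the variance of $\psi$ divided by $1-1/r$. Finally,
\[
-\Psi^2Y=\sum_{v\mid\infty}\int d\psi\wedge d^c\psi\wedge c_1(Y)\ll g,
\]
because $c_1(Y)\leq2c_1(N_1+N_2)$ and the map $X\to\mathbb P^{r-1}$ has degree at most $2g-2$. By the Hodge index theorem, $(M\Psi Y)^2\leq(M^2Y)(\Psi^2Y)$. Hence $Q\gg1/(gr^4)$.

\subsection{A section vanishing along the diagonal}
Let $0<\varepsilon\leq1/2g$.

\begin{lemma}\label{lem:siegel}
There are $0<c\preceq\varepsilon^3h\log(1/\varepsilon)$, an integer $k>0$, and a non-zero section $\sigma$ of $kY$ vanishing to order at least $\varepsilon k$ along $\Delta$, such that $\log\|\sigma\|_v\leq\one_vck$ for all $v$.
\end{lemma}
\begin{proof}
Let $k$ be large and divisible. Since $(Y+c)^3\geq3c$, at least $\exp([K:\Q]ck^3/2+o(k^3))$ sections satisfy the norm conditions.

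Suppose that two of them agree to order $j<\varepsilon k$ along $\Delta$. The $j$-th coefficient of their difference is a section $s$ of $j\Ob$, because $Y|_\Delta$ is trivial. Apply Cauchy's estimate on $\{x\}\times D_x$, with radius $\sqrt\varepsilon$ at infinite places. By \eqref{eq:gen} and Lemma \ref{lem:green},
\[
\log\|s\|_v\leq b_v:=\one_vck+O\big(\varepsilon k(\ell_v+\one_v\log(1/\varepsilon))\big).
\]

The sections of $j\Ob$ obeying these bounds at finite places form a lattice. Give it the norm $\max_{v\mid\infty}e^{-b_v}\sup\|s\|_v$. As $N$ is nef, every $s\neq0$ has $\sum_v\log\sup\|s\|_v\geq-j\kappa$. So non-zero lattice vectors have norm at least $e^{-B}$, where
\[
B=\varepsilon k\kappa+\sum_vb_v\leq k\big(c+g^{O(1)}\varepsilon h\log(1/\varepsilon)\big).
\]
Hence there are at most $(3e^B)^{[K:\Q]h^0(j\Omega)}$ possibilities for $s$.

Now $\sum_{j<\varepsilon k}h^0(j\Omega)\leq g\varepsilon^2k^2+O(k)$, and $g\varepsilon^2\leq1/8$. So for $c$ of the stated size, two distinct sections agree to order $\varepsilon k$. Take their difference, and double $c$.
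\end{proof}

Write
\[
\tfrac1k\operatorname{div}\sigma=\varepsilon'\Delta+D,\qquad D=\sum m_ZZ,
\]
where $\varepsilon'\geq\varepsilon$ and the $Z\neq\Delta$ are geometrically irreducible. Comparing degrees gives $\varepsilon'\leq1$ and $\sum m_Zd_Z\leq2$. Put
\[
\theta_v=\one_vc-\tfrac1k\log\|\sigma\|_v\geq0,\qquad I_v=\iint\theta_v\,d\mu\,d\mu,\qquad H=L_1+L_2.
\]
Apply \eqref{eq:ind} to $\sigma$ and two nef classes. All terms are non-negative, so \eqref{eq:triple} and Lemma \ref{lem:kappa} give
\begin{equation}\label{eq:small}
\sum_vI_v\ll Q+c,\qquad N_1\cdot Y\cdot D\ll Q+c,\qquad H^2\cdot D\preceq h.
\end{equation}

Both $Y$ and $\Db$ have curvature $\mu$ on the fibres of $p_1$. Hence
\[
c_1(N_1)c_1(Y)=c_1(N_1)c_1(\Db)=\mu\otimes\mu.
\]
Computing $N_1\cdot Y\cdot\Db$ with the canonical section of $\Db$ therefore gives zero. Computing it with $\sigma$ instead, we obtain
\begin{equation}\label{eq:signal}
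\varepsilon'\kappa=N_1\cdot\Db\cdot D+\sum_vI_v-c.
\end{equation}

We split the main term according to $G_v=\lambda_v+F_v$. For a class $M$ on a curve $Z\neq\Delta$, define
\[
E_Z(M)=M\cdot\Db\cdot Z-\sum_v\int_ZF_v\,c_1(M)=M\cdot(Z\cap\Delta)+\sum_v\int_Z\lambda_v\,c_1(M).
\]

\subsection{Points near the diagonal}
\begin{lemma}\label{lem:EY}
We have $E_Z(Y)\leq O(d_Z)$.
\end{lemma}
\begin{proof}
The term $Y\cdot(Z\cap\Delta)$ is zero. At a finite place, $(x,y)\mapsto x-y$ maps the open set $\{\lambda_v>0\}$ into $J^+$. So $c_1(Y|_Z)$ vanishes on this set, and the place contributes nothing.

At an infinite place, $c_1(Y|_Z)$ has mass at most $2d_Z$. So only pairs $(x,y)$ at small distance matter. Cover $M_v$ by discs $D_a$ with bounded overlap, so that each such pair lies in $\{|z|,|z'|\leq1/4\}$ for some $a$. On $D_a\times D_a$, the form $c_1(Y)$ is an absolute multiple of $dd^c\Phi$, where
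\[
\Phi=\frac1r\sum_j\Big|\int_z^{z'}\omega_j\Big|^2.
\]
For $|z|,|z'|\leq1/2$ we have $\Phi\ll\mu(D_a)|z-z'|^2$. Let $\chi$ be a fixed cut-off function supported there. Then
\[
\int_Z\chi\log\frac2{|z-z'|}\,dd^c\Phi=\int_Z\Phi\,dd^c\Big(\chi\log\frac2{|z-z'|}\Big)\ll\mu(D_a)\,d_Z,
\]
since $Z\cap(D_a\times D_a)$ has area $O(d_Z)$. Now sum over $a$.
\end{proof}

\begin{lemma}\label{lem:EN}
If $e$ is primitive, then $\sum m_ZE_Z(N_1)\preceq1+\sqrt{(Q+c)h}$.
\end{lemma}
\begin{proof}
Work on the normalisation of a component $Z$. Choose $a,b\geq0$ so that
\[
M=N_1-aY,\qquad M'=\Db-bY
\]
have degree zero on $Z$. By Proposition \ref{prop:deg} and \eqref{eq:diag}, $a,b\preceq1$. Since $N_1$ and $Y$ are nef,
\[
-M^2\leq2a\,N_1YZ,\qquad M\cdot Y\leq N_1YZ.
\]
By \eqref{eq:diag}, $M'+Q$ is a difference of nef classes $U,U'$ such that $g^{O(1)}H-U$ and $g^{O(1)}H-U'$ are nef. Hence $-M'^2\leq2\,UU'Z\preceq H^2Z$.

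The function $F_v$ is $O(1)$-Lipschitz. The two projections from $Z$ to $M_v$ have total Dirichlet energy $O(d_Z\ell_v)$, because they are holomorphic maps or harmonic morphisms of graphs. So $F_v|_Z$ has energy $O(d_Z\ell_v)$. Approximate it by smooth or model functions, and apply the Cauchy--Schwarz inequality given by the Hodge index theorem. We get
\[
E_Z(M)=M\cdot M'+b\,M\cdot Y-\sum_v\int_ZF_v\,c_1(M)\preceq\sqrt{(N_1YZ)(H^2Z+d_Zh)}+N_1YZ.
\]
Now $E_Z(N_1)=E_Z(M)+aE_Z(Y)$. Sum over $Z$, using Lemma \ref{lem:EY}, Cauchy--Schwarz, \eqref{eq:small} and $Q+c\preceq h$.
\end{proof}

\subsection{The contribution of the skeleton}
\begin{lemma}\label{lem:F}
Put $I_v'=I_v+\one_v$. Then
\[
\int_DF_v\,c_1(N_1)\leq O\Big(I_v'+\varepsilon^2\ell_v+\sqrt{I_v'\ell_v}\,\log(1/\varepsilon)\Big).
\]
\end{lemma}
\begin{proof}
For $x\in M_v$, let $D_x$ be the restriction of $D$ to the fibre of $p_1$ over $x$. At a finite place we extend scalars so that $x$ becomes a rational point. At an infinite place we discard finitely many $x$. The divisor $\nu_x=\varepsilon'[x]+D_x$ has degree one. By the Poincar\'e--Lelong formula,
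\[
\theta_v(x,y)=m(x)+\int G_v(w,y)\,d\nu_x(w),\qquad m(x)=\int\theta_v(x,\cdot)\,d\mu\geq0.
\]
Define a function on $M_v$ by
\[
u_x(y)=m(x)+\int F_v(w,y)\,d\nu_x(w)+C_0\one_v.
\]
It is $O(1)$-Lipschitz, and $\iint u_x(y)\,d\mu\,d\mu\ll I_v'$. It is non-negative for a suitable absolute $C_0$. Indeed, at a finite place it equals $\theta_v(x,y)$ on $M_v$, and at an infinite place we average the inequality $\theta_v\geq0$ over $D_y$. As $F_v(x,x)\geq-O(\one_v)$,
\[
\int_DF_v\,c_1(N_1)=\iint F_v(w,x)\,dD_x(w)\,d\mu(x)\leq\int u_x(x)\,d\mu(x)+O(\one_v).
\]

If $\ell_v=0$ we are done. Otherwise let $S_t=\{x:u_x(x)>C_1t\}$, with $C_1$ absolute and large. Use the partition \eqref{eq:cells}. If $x\in S_t$, then $u_x\geq t$ on the cell containing $x$. Therefore
\[
I_v'\gg t\sum_{\text{cells }U}\mu(S_t\cap U)^2\gg\frac{t^2\mu(S_t)^2}{\ell_v}.
\]
So $\mu(S_t)\ll\sqrt{I_v'\ell_v}/t$. Integrate this from $t=\max(\one_v,\varepsilon^2\ell_v)$ to $t=\ell_v$. On $S_{\ell_v}$ use the bound $u_x(x)\leq\int u_x\,d\mu+O(\ell_v)$. The lemma follows.
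\end{proof}

\subsection{Proof of Proposition \ref{prop:Q}}
Let $e$ be primitive, and suppose that $1+Q\leq\varepsilon^3h$. Then $\omega_a^2\geq h/2$, so $\kappa\succeq h$ by Lemma \ref{lem:kappa}. Also $1+Q+c\preceq\varepsilon^3h\log(1/\varepsilon)$. Insert Lemmas \ref{lem:EN} and \ref{lem:F} into \eqref{eq:signal}. Sum over $v$ using Cauchy--Schwarz, \eqref{eq:small} and Lemma \ref{lem:ell}. This gives
\[
\varepsilon h\preceq\big(\varepsilon\log(1/\varepsilon)\big)^{3/2}h.
\]
That is false for $\varepsilon=g^{-C_2}$, with $C_2$ a large absolute constant. Hence $h\preceq1+Q$. Since $Q\succeq1$, we have $h\preceq Q$. \qed

\section{Bounding large points}\label{sec:vojta}
In this section we run Vojta's argument \cite{V2} for the height $N$. The projector need not be primitive.

\begin{proposition}\label{prop:vojta}
There is an absolute $C_3$ such that, if $N(x)\geq g^{C_3}h$ and $N(y)\geq g^{C_3}N(x)$, then
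\[
\langle e\bx,e\by\rangle\leq\tfrac34|e\bx|\,|e\by|.
\]
\end{proposition}

We use the one-point case of Vojta's form of Dyson's lemma.

\begin{theorem}[\cite{V1}]\label{thm:dyson}
Let $\mathcal V$ be a line bundle on $X\times X$, of degrees $d_1,d_2>0$ in the first and second variables. Let $\sigma\neq0$ be a section. Let $I$ be the least value of $i/d_1+j/d_2$ over the non-zero Taylor coefficients $\sigma_{ij}$ at a given point. Then
\[
\min(I,1)^2\leq\frac{\deg(\mathcal V^2)}{d_1d_2}+(2g-1)\frac{d_2}{d_1}.
\]
\end{theorem}

\begin{proof}[Proof of Proposition \ref{prop:vojta}]
Suppose that the inequality fails. Choose a rational $t$ very close to $\sqrt{N(y)/N(x)}$. Choose a rational $\alpha\leq0.72$ such that $\beta:=\alpha^2-1/r$ is small and positive. Put
\[
V=\alpha(tN_1+N_2/t)-P_e/r.
\]
Then $\deg(V^2)=2\beta$ and $V(x,y)\leq-tN(x)/20$.

We have $V=M-M'$ for the nef classes
\[
M=(1+\alpha)(tN_1+N_2/t),\qquad M'=tN_1+N_2/t+P_e/r.
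\]
Here $M^2M'\ll tQ\preceq th$. By Riemann--Roch, $h^0(kV)\geq\beta k^2+O(k)$. Approximate $M$ and $M'$ by nef models, and add the same small ample class to both. Yuan's inequality and Minkowski's theorem then give, for large $k$, a non-zero section $\sigma$ of $kV$ with
\[
\sum_v\log\sup\|\sigma\|_v\preceq kth/\beta.
\]

Let $\sigma_{ij}$ realise the index $I$ at $(x,y)$, where $d_1=k\alpha t$ and $d_2=k\alpha/t$. By Theorem \ref{thm:dyson}, $I^2\leq g\beta+2g/t^2<1$. In particular $i+j\ll kt$.

Now $\sigma_{ij}$ is a non-zero element of the fibre of $kV+i\Ob_1+j\Ob_2$ at $(x,y)$. By Cauchy's estimate on $D_x\times D_y$, \eqref{eq:gen} and Lemma \ref{lem:green},
\[
\log\|\sigma_{ij}\|_v\leq\log\sup\|\sigma\|_v+O(kt\ell_v).
\]
Lemma \ref{lem:bh} gives $\Ob(x)\preceq N(x)$ and $\Ob(y)\preceq N(y)$. So $i\,\Ob(x)+j\,\Ob(y)\preceq IktN(x)$. The product formula now yields
\[
N(x)\preceq IN(x)+h/\beta.
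\]
Take $\beta$ comparable to a sufficiently small fixed power of $1/g$, and then take $C_3$ large. This is a contradiction.
\end{proof}

\section{Bounding the number of points}\label{sec:count}
\subsection{Points near a subspace}
Put $R=g\max(1,h/Q)$. By Proposition \ref{prop:Q}, $R\preceq h$ always, and $R\preceq1$ if $e$ is primitive.

\begin{proposition}\label{prop:count}
There is an absolute $C_4$ such that, for every subspace $W\subset J(\Qb)\otimes\R$ of dimension $b$,
\[
\#\{x\in X(\Qb):\dist(e\bx,W)\leq R^{-C_4}|\bx|\}\leq R^{C_4}8^b.
\]
\end{proposition}
\begin{proof}
Take $m\geq2$ distinct points $x_i$ with $N(x_i)\leq T$, and put $\mathbf s=\frac1m\sum\bx_i$. Sum \eqref{eq:diag} over the pairs $(x_i,x_j)$ with $i\neq j$. Lemmas \ref{lem:green}(3), \ref{lem:ell} and \ref{lem:bh} give
\begin{equation}\label{eq:mumford}
\frac Q2+|\mathbf s|^2\leq2T+g^{O(1)}\,\frac{T+h\log m}m.
\end{equation}
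Taking $T=Q/8$ shows that at most $R^{O(1)}$ points have $N(x)\leq Q/8$.

For the other points of our set, Lemma \ref{lem:bh} gives $|\bx|\leq R^{O(1)}|e\bx|$. So $\dist(e\bx,W)\leq10^{-3}|e\bx|$ if $C_4$ is large. The unit sphere of $W$ is covered by $8^b$ balls of radius $0.3$. Hence these points fall into at most $8^b$ groups, within each of which
\[
\langle e\bx,e\by\rangle\geq\tfrac45|e\bx|\,|e\by|.
\]

Fix a group, and consider its points in a shell $t\leq|e\bx|\leq1.1\,t$. In \eqref{eq:mumford} we have $|\mathbf s|^2\geq0.8\,t^2$. As $r\geq2$, we can take $2T=0.605\,t^2$. Since $t^2\gg Q$, the shell contains at most $R^{O(1)}$ of the points.

Those with $Q/8<N(x)<g^{C_3}h$ lie in $O(\log R)$ shells. By Proposition \ref{prop:vojta}, the remaining points of the group lie in $O(\log g)$ shells.
\end{proof}

\subsection{Varying the quotient}\label{sec:end}
We now return to complex curves.

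\begin{proposition}\label{prop:vary}
Let $B$ be an abelian variety of dimension at least two, and let $x_0\in X(\C)$. Let $\Lambda\subset B(\C)\otimes\Q$ be a subspace of dimension $b$.
\begin{enumerate}
\item If $w\in\Hom(J,B)\otimes\Q$ is primitive, then at most $g^{O(1)}8^b$ points $x$ satisfy $w(x-x_0)\in\Lambda$.
\item Let $\mathcal U\subset\Hom(J,B)\otimes\Q$ be a subspace of dimension $a$. Suppose that $\mathcal U$ and $\Lambda$ are stable under $\End(B)$. Then at most $g^{O(a)}8^b$ points $x$ satisfy $w(x-x_0)\in\Lambda$ for some primitive $w\in\mathcal U$.
\end{enumerate}
If $X$ is defined over $\Qb$, the same holds with `surjective' in place of `primitive' and $gh$ in place of $g$.
\end{proposition}
\begin{proof}
It suffices to bound any finite set of such points. Spread out all the data over a $\Qb$-variety, including the present ring $\End(B)$ and one $w$ for each point. Primitivity only concerns morphisms onto curves of genus at least two. These have degree less than $g$, so they form a bounded family, and primitivity is a constructible condition. A general specialisation to $\Qb$ therefore preserves it. It also keeps the points distinct and does not increase $a$ or $b$. If $X$ is defined over $\Qb$, we keep it fixed. So we may work over $\Qb$.

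For (1), let $e$ be the projector with the same connected kernel as $w$. Then $e\bx$ lies in a subspace of dimension at most $b+1$, and Proposition \ref{prop:count} applies.

For (2), use a polarisation of the original $B$, with adjoint $\dagger$. Replace each $w$ by $(ww^\dagger)^{-1/2}w\in\mathcal U_\R$. We still have $w(x-x_0)\in\Lambda_\R$. Now $ww^\dagger=1$, and $w^\dagger w$ is the rational projector attached to $w$.

Give $\mathcal U_\R$ the operator norm on Lie algebras. It dominates the operator norm for N\'eron--Tate heights, since $\|u\|^2-u^\dagger u$ is positive semidefinite. Let $R_0$ bound $R$ for all the projectors involved. Thus $R_0=g^{O(1)}$, or $R_0=(gh)^{O(1)}$ in the last assertion. Cover the unit ball of $\mathcal U_\R$ by $R_0^{O(a)}$ sets of diameter $R_0^{-C_4}$.

In each set which contains one of our maps, choose one, say $w_0$. Let $e=w_0^\dagger w_0$, with its class $\xi$. If the map $w$ attached to $x$ lies in this set, then
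\[
e\bx=w_0^\dagger w\bx+w_0^\dagger(w_0-w)\bx.
\]
The second term has norm at most $R^{-C_4}|\bx|$. The first lies in $w_0^\dagger(\Lambda_\R+\mathcal U_\R(x_0-\xi))$, which has dimension at most $a+b$. Apply Proposition \ref{prop:count}.
\end{proof}

\begin{lemma}\label{lem:descent}
Let $\dim B\geq2$, and let $\mathcal U\subset\Hom(J,B)\otimes\Q$ contain a surjection. Suppose that, whenever $w\circ q^*$ is surjective for some $w\in\mathcal U$ and $q:X\to X'$, all of $\mathcal U$ vanishes on $\Prym(q)$. Then the bounds of Proposition \ref{prop:vary} in terms of $g$ hold for all surjective $w\in\mathcal U$.
\end{lemma}
\begin{proof}
Consider the morphisms $q_0:X\to X_0$ such that $\mathcal U$ vanishes on $\Prym(q_0)$. For these, $X_0$ has genus at least two, so $\deg q_0<g$. Choose one of maximal degree.

Every $w\in\mathcal U$ factors as $w'\circ q_{0*}$. If $w'\circ q^*$ is surjective for some $q:X_0\to X'$, then so is $w\circ(qq_0)^*$. By the hypothesis and maximality, $\deg q=1$. So $w'$ is primitive whenever $w$ is surjective. Apply Proposition \ref{prop:vary} to $X_0$, and multiply by $\deg q_0$.
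\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:iso}}
For part (2) and the corollary, take
\[
B=A,\qquad\mathcal U=\Q\pi,\qquad\Lambda=\Gamma\otimes\Q+\Q f(x_0).
\]
Suppose that $\pi\circ q^*$ is surjective. Under property (P), $\pi(\Prym(q))$ has no factor in common with $A$, so it is zero. Under the hypothesis of the corollary, $\Jac(X')$ contains each simple factor of $A$ with its full multiplicity in $J$. So again $\pi(\Prym(q))=0$. Lemma \ref{lem:descent} gives the bound $g^{O(1)}8^\rho$. For the statement on rational points, define $f$ using a rational base point and take $\Gamma=A(K)$.

For part (1), suppose that $f(x)\in\Gamma+H$, where $H$ has codimension at least two. Under either hypothesis, $J\to A/H$ is surjective. In the second case this is because $f(X)\subset H+\pi(J)$. The variety $A/H$ has a quotient $B$ which is either simple of dimension at least two, or a product of two elliptic curves. Up to isogeny there are at most $n^2$ possibilities for $B$. Fix one, and put
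\[
U=\Hom(A,B)\otimes\Q,\qquad\mathcal U=U\circ\pi,\qquad\Lambda=U\cdot\Gamma+U\cdot f(x_0).
\]
The endomorphism ring of a simple complex abelian variety has rank at most twice its dimension. So $\dim U\leq4n$ and $\dim\Lambda\leq4n(\rho+1)$. By construction, $w(x-x_0)\in\Lambda$ for some surjective $w\in\mathcal U$.

If some $w\circ q^*$ is surjective, then $\pi(q^*\Jac(X'))$ has dimension at least two and involves every simple factor of $B$. By property (P), $\mathcal U$ then vanishes on $\Prym(q)$. So Lemma \ref{lem:descent} applies. Summing over $B$, the number of points is at most
\[
n^2g^{O(n)}8^{4n(\rho+1)}\leq g^{Cn}8^{4n\rho}.
\]

Part (3) follows from the same choices of $B$, $\mathcal U$ and $\Lambda$, using the last assertion of Proposition \ref{prop:vary} in place of Lemma \ref{lem:descent}. \qed

\end{document}
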